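\documentclass[12pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thm2}{Theorem}
\newtheorem*{cor2}{Corollary}
\newtheorem*{conjT}{Conjecture T}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\G}{\mathbf{G}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\V}{\mathbf{V}}
\renewcommand{\P}{\mathbf{P}}
\renewcommand{\L}{\mathbf{L}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\Y}{\mathrm{Y}}
\newcommand{\Hc}{\mathrm{H}_c}
\newcommand{\Rgc}{\mathrm{R}\Gamma_c}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Fl}{\mathcal{B}}
\newcommand{\Zl}{\mathbb{Z}_\ell}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\bs}{\mathbf{s}}
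\newcommand{\tw}[1]{\langle #1\rangle}

\begin{document}

\title{Torsion in the cohomology of Deligne--Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dudas conjectured that the integral $\ell$-adic cohomology of a Deligne--Lusztig variety has no torsion when $\ell$ does not divide the order of the finite reductive group. We disprove this conjecture. For such primes, the cohomology of any finite simplicial complex occurs as a direct summand of the cohomology of a Deligne--Lusztig variety of $\GL_N$, with $N$ polynomial in the size of the complex. In particular the torsion primes grow faster than any power of the rank.
\end{abstract}

\section*{Introduction}

Let $\G$ be a connected reductive group over $\overline{\mathbb{F}}_p$, with a Frobenius endomorphism $F$ and finite group of fixed points $G=\G^F$. To an element $w$ of the Weyl group, Deligne and Lusztig \cite{DeLu} attached a smooth variety $\X(w)$ acted on by $G$. Its rational $\ell$-adic cohomology, for $\ell\neq p$, is the source of the unipotent characters of $G$. To obtain modular representations from $\X(w)$ one has to work over $\Zl$, and the first difficulty is the torsion of the groups $\Hc^i(\X(w),\Zl)$.

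For Coxeter elements this difficulty has been studied closely. Building on the work of Lusztig \cite{Lu} and of Bonnaf\'e and Rouquier \cite{BR2}, Dudas \cite{Du3,Du4} proved torsion-freeness statements which yield Brauer trees and cases of Brou\'e's abelian defect group conjecture. The starting point of \cite{Du4} is that a Coxeter variety has torsion-free cohomology as soon as $\ell$ is prime to $|G|$. In \cite[Remark 2.2]{Du4} it is proposed that this is a general fact.

\begin{conjT}[Dudas]
If $\ell$ does not divide $|G|$, then $\Hc^i(\X(w),\Zl)$ is torsion-free for all $w$ and all $i$.
\end{conjT}

\noindent For these primes the group algebra of $G$ in characteristic $\ell$ is semisimple, so the representation theory of $G$ gives no reason for torsion to appear. The Brauer trees of unipotent blocks have since been determined \cite{DuRou,CDR}, and there has been progress on individual rational cohomology groups \cite{BDR,Et}, but to our knowledge Conjecture T has remained open. We show that it is false, and that the torsion which it excludes can be prescribed at will.

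\begin{thm2}
Let $\mathsf{S}$ be a finite simplicial complex. There are an integer $N$, bounded by a fixed polynomial in the number of simplices of $\mathsf{S}$, and an element $w\in\Sym_N$ with the following property. For every prime power $q$ and every prime $\ell$ not dividing $|\GL_N(q)|$, the $\Zl$-module $\bigoplus_i\widetilde{\mathrm{H}}^i(\mathsf{S},\Zl)$ is isomorphic to a direct summand of $\bigoplus_i\Hc^i(\X(w),\Zl)$.
\end{thm2}

The hypothesis forces $\ell>N$, so the bound on $N$ is essential. Since $\mathbb{Z}/\ell$ occurs in the cohomology of a complex with $O(\log\ell)$ simplices, we obtain the following.

\begin{cor2}
There are constants $c>0$ and $N_0$ such that, for all $N\geq N_0$ and all $q$, every prime $\ell\leq\exp(N^c)$ not dividing $|\GL_N(q)|$ is a torsion prime for some Deligne--Lusztig variety $\X(w)$ of $\GL_N(q)$.
\end{cor2}

\noindent For a given $q$, almost all primes below $\exp(N^c)$ qualify when $N$ is large. The conjecture also fails in every other family of classical groups (Corollary \ref{cor:classical}). This may be compared with Williamson's discovery of large torsion in the intersection cohomology of Schubert varieties \cite{Wi}. His examples do not enter our proof.

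\smallskip

We work with the varieties attached to positive braids, and we cut out a direct summand of their cohomology by a character of a Sylow $p$-subgroup and an extreme eigenvalue of $F$. On this summand a high power of a full twist behaves like a closed incidence condition between flags. This allows us to identify the summand with the cochain complex of the independence complex of a graph. Several of the ideas have precedents:
\begin{itemize}
\item the use of Bruhat cells to compute Whittaker components of Deligne--Lusztig cohomology goes back to \cite{Du1};
\item the approximation of projectors by full twists is due to Rozansky \cite{Ro}, see also \cite{Ca}, and Section \ref{se:stalk} is modelled on the Markov move in $\mathfrak{sl}_r$ link homology \cite{MS,Ca};
\item independence complexes appear in extreme Khovanov homology \cite{GMS} and in the cohomology of acyclic cluster varieties \cite{LS}.
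\end{itemize}
No result on link homology or cluster varieties is used below.

\smallskip

Section \ref{se:prelim} collects what we need on independence complexes and on convolution. In Section \ref{se:whit} we define the summand and express it, in top weight, as a stalk. In Section \ref{se:main} we construct a braid from a graph, replace the braid by a permutation, and prove the results above.

\section{Preliminaries}\label{se:prelim}

\subsection{Homological methods}

\noindent\thesubsection.1. \textbf{Weights.} Let $q$ be a power of $p$ and let $\ell\neq p$ be a prime. We denote by $e$ the order of $q$ modulo $\ell$, and by $\Lambda$ the ring of integers of a finite unramified extension of $\mathbb{Q}_\ell$ containing the $p$-th roots of unity. If $M$ and $M'$ are finitely generated $\Zl$-modules and $M\otimes\Lambda$ is a direct summand of $M'\otimes\Lambda$, then $M$ is isomorphic to a direct summand of $M'$, by the structure theorem. We may therefore work over $\Lambda$.

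Let $M$ be a finitely generated $\Lambda$-module with an automorphism $F$. We write $M_i$ for the largest submodule on which $F-q^i$ is topologically nilpotent. It is a direct summand of $M$, and $M\mapsto M_i$ is exact. We say that $M$ \emph{has weights in} a set $S\subset\mathbb{Z}$ if $M=\sum_{i\in S}M_i$. Thus $\Lambda(-1)$ has weight $1$. The module $M_i$ depends only on $i$ modulo $e$. Whenever we compare weights, all the modules involved will have weights in a common interval containing at most $e$ integers, and weights are taken in that interval.

\medskip

\noindent\thesubsection.2. \textbf{Independence complexes.} The \emph{independence complex} $\Ind(\Gamma)$ of a finite simple graph $\Gamma$ has as simplices the sets of pairwise non-adjacent vertices. The barycentric subdivision of a simplicial complex $\mathsf{S}$ is of this form: take the graph whose vertices are the simplices of $\mathsf{S}$ and whose edges are the incomparable pairs. The next lemma is a variant of a result of Csorba \cite{Cs}.

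\begin{lem}\label{lem:contract}
Let $x-a-b-y$ be a path in $\Gamma$, where $a$ and $b$ have degree $2$, and $x$ and $y$ are distinct and non-adjacent. Let $\Gamma'$ be obtained by deleting $a,b$ and identifying $x$ with $y$. Then $\Ind(\Gamma)$ is homotopy equivalent to the suspension of $\Ind(\Gamma')$.
\end{lem}

\begin{proof}
Let $L$ be the independence complex of $\Gamma\smallsetminus\{x,a,b,y\}$. Let $L_x$ (resp.\ $L_y$) consist of the simplices of $L$ containing no neighbour of $x$ (resp.\ $y$), and put $L'=L_x\cap L_y$. Then $\Ind(\Gamma')$ is the mapping cone of $L'\subset L$, and
\[
\Ind(\Gamma)=(L*\{a,b\})\cup(L_x*[x,b])\cup(L_y*[y,a])\cup(L'*[x,y]).
\]
The union of the first three terms deformation retracts onto $L*\{a,b\}$ by $x\mapsto b$, $y\mapsto a$. The last term is a cone attached along $L'*\{x,y\}$. Hence $\Ind(\Gamma)$ is equivalent to the mapping cone of the suspension of $L'\subset L$.
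\end{proof}

The following construction is standard; see \cite{Ne} for sharper results.

\begin{lem}\label{lem:small}
For $m\geq2$ there is a simplicial complex $\mathsf{S}$ with $O(\log m)$ simplices such that $\mathrm{H}^2(\mathsf{S},\Zl)\simeq\Zl/m$ for all $\ell$.
\end{lem}

\begin{proof}
Write $m=\sum_{i=0}^k\varepsilon_i2^i$ in base $2$. Triangulate the $2$-complex of the presentation $\langle g_0,\dots,g_k\mid g_{i+1}=g_i^2,\ \prod g_i^{\varepsilon_i}=1\rangle$ of $\mathbb{Z}/m$. It has as many relations as generators, and their total length is $O(\log m)$.
\end{proof}

\subsection{Geometric methods}

From now on $\G=\GL_N$, with its standard Frobenius endomorphism over $\mathbb{F}_q$. We write $\Fl$ for the flag variety, $\B$ for the upper triangular Borel subgroup, $\U$ for its unipotent radical, and $s_1,\dots,s_{N-1}$ for the simple reflections of $W=\Sym_N$. The length function is denoted by $l$. We write $\bs_i$ for the generators of the braid group $B_N$, and $\mathbf{x}$ for the positive lift of $x\in W$. For a set $J$ of simple reflections, $w_J$ is the longest element of $W_J$ and $\pi_J=\mathbf{w}_J^2$ is the full twist. The full twist $\pi$ of $B_N$ is central, and $\pi\mathbf{x}^{-1}$ is positive for all $x\in W$. A \emph{string} is a set of consecutive simple reflections.

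\medskip

\noindent\thesubsection.1. \textbf{Kernels.} A \emph{kernel} is an object of the $\G$-equivariant bounded derived category of constructible $\Lambda$-sheaves on $\Fl\times\Fl$, over $\mathbb{F}_q$. Convolution (with compact supports) is written as a product. Let $\Delta_x$ and $\nabla_x$ be the $!$- and $*$-extensions of the constant sheaf, placed in degree $0$, on the orbit of relative position $x\in W$. The unit is $\delta=\Delta_1$. We denote by $C_J$ the constant sheaf on the closure of the orbit of $w_J$, and put $C_s=C_{\{s\}}$.

We write $K\tw{a}$ for the Tate twist $K(-a)$ up to an unspecified cohomological shift, and use the same notation for graded modules. A kernel is \emph{filtered by} a list of kernels if it is obtained from shifts of these, each used once, by successive distinguished triangles. The following facts are standard computations on projective lines and flag varieties of Levi subgroups.
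\begin{itemize}
\item If $l(xy)=l(x)+l(y)$ then $\Delta_x\Delta_y\simeq\Delta_{xy}$. The kernel $\Delta_s$ is invertible, with inverse $\nabla_s[2](1)$. Hence each braid $\beta$ defines a kernel $\Delta_\beta$, multiplicatively up to isomorphism.
\item If $xs<x$ then $\Delta_x\Delta_s$ is filtered by $\Delta_{xs}\tw{1}$, $\Delta_x\tw{1}$ and $\Delta_x$.
\item The kernel $\Delta_s^{-1}$ is filtered by $\Delta_s\tw{-1}$, $\delta\tw{-1}$ and $\delta$.
\item If $s\in J$ then $\Delta_sC_J\simeq C_J\Delta_s\simeq C_J\tw{1}$. Kernels attached to disjoint sets of strands commute.
\end{itemize}
We say that $K$ is \emph{of type} $[a,b]$ if it is filtered by kernels $\Delta_x\tw{i}$ with $a\leq i\leq b-l(x)$. The kernels $\Delta_s$, $\Delta_s^{-1}$ and $C_J$ are of type $[0,1]$, $[-1,0]$ and $[0,l(w_J)]$ respectively. By the first two facts, types add under convolution.

For a positive braid $\beta=\bs_{i_1}\cdots\bs_{i_k}$, the Deligne--Lusztig variety $\X(\beta)$ of \cite{BMi} consists of the sequences of flags $(\B_0,\dots,\B_k)$ with $\B_k=F(\B_0)$ and $(\B_{j-1},\B_j)$ in relative position $s_{i_j}$. One has $\X(\mathbf{w})\simeq\X(w)$ for $w\in W$. By base change,
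\begin{equation}\label{eq:DL}
\Rgc(\X(\beta),\Lambda)\simeq\Rgc\big(\Fl,(\mathrm{id},F)^*\Delta_\beta\big).
\end{equation}
If $\beta$ is viewed in $B_{N'}$ with $N'>N$, then $\X(\beta)$ is replaced by a disjoint union of copies of itself.

\medskip

\noindent\thesubsection.2. \textbf{Full twists.} We first let one strand wind around its neighbours.

\begin{lem}\label{lem:wind}
Let $j\geq1$, $J=\{s_{a+1},\dots,s_{a+j-1}\}$ and $J^+=J\cup\{s_a\}$. Put
\[
L=\bs_a\bs_{a+1}\cdots\bs_{a+j-1}\,\bs_{a+j-1}\cdots\bs_{a+1}\bs_a .
\]
Then $\Delta_LC_J$ is filtered by $C_{J^+}\tw{j}$, $C_{J^+}\tw{j-1}$ and $C_J\tw{j-1}$.
\end{lem}

\begin{proof}
We may work with flags in a subquotient of dimension $j+1$. Let $D$ and $D'$ be the lines of the initial and final flags. The first half of $L$ amounts to choosing a hyperplane $H$ not containing $D$, and the second half to choosing a line not contained in $H$. So $\Delta_LC_J$ is the direct image with compact supports of the family $\{H\mid D\not\subset H,\ D'\not\subset H\}$.

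This family is open in the $\mathbb{A}^j$-bundle $\{H\mid D\not\subset H\}$, which contributes $C_{J^+}\tw{j}$. Its complement is an $\mathbb{A}^{j-1}$-bundle over the locus $D\neq D'$. The constant sheaf on that locus is filtered by $C_{J^+}$ and $C_J$.
\end{proof}

\begin{lem}\label{lem:twist}
Let $J$ be a string, $l_J=l(w_J)$ and $m\geq1$. Then $\Delta_{\pi_J}^m$ is filtered by
\begin{itemize}
\item[$\mathrm{(i)}$] exactly one copy of $C_J\tw{(2m-1)l_J}$;
\item[$\mathrm{(ii)}$] kernels $C_J\tw{a}$ with $0\leq a<(2m-1)l_J$;
\item[$\mathrm{(iii)}$] kernels of type $[0,2ml_J-m]$.
\end{itemize}
\end{lem}

\begin{proof}
The case $J=\varnothing$ is trivial. We pass from $J$ to $J^+$, with the notation of Lemma \ref{lem:wind}. We have $l_{J^+}=l_J+j$ and $\pi_{J^+}^m=L^m\pi_J^m$. Since $\Delta_L^m$ is of type $[0,2mj]$, it sends the terms (iii) for $J$ to terms (iii) for $J^+$.

We have $\Delta_LC_{J^+}\simeq C_{J^+}\tw{2j}$. Applying Lemma \ref{lem:wind} repeatedly, we see that $\Delta_L^mC_J$ is filtered by $C_J\tw{m(j-1)}$ and by the kernels
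\[
C_{J^+}\tw{\,i(j-1)+(j-\varepsilon)+2j(m-1-i)\,},\qquad 0\leq i<m,\quad\varepsilon\in\{0,1\}.
\]
The largest of these twists is $(2m-1)j$, and it occurs only for $i=\varepsilon=0$. This gives the terms (i) and (ii). Finally, for $0\leq a\leq(2m-1)l_J$ the kernel $C_J\tw{a+m(j-1)}$ is of type $[0,2ml_J+m(j-1)]$, so it is a term (iii) for $J^+$.
\end{proof}

\section{A Whittaker summand of the cohomology}\label{se:whit}

In this section $N=nr$ with $n,r\geq2$. We divide the $N$ strands into $n$ consecutive \emph{blocks} of $r$ strands, and we put
\[
J_0=\{s_i\mid r\nmid i\},\qquad C=C_{J_0},\qquad t=2\,l(w_{J_0}).
\]
We assume that $e>4N^2$. The modules whose weights we compare in this section all have weights in $[-N^2,3N^2]$, as one reads off from the types of the kernels using Proposition \ref{prop:theta}(i).

\subsection{The functor $\Theta$}

Fix a non-trivial character $\psi_0:\mathbb{F}_q\to\Lambda^\times$, and define a character of $\U^F$ by
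\[
\psi(u)=\psi_0\Big(\sum_{n\nmid i}u_{i,i+1}\Big).
\]
It is thus regular on $r$ diagonal blocks of size $n$. Let $e_\psi\in\Lambda\U^F$ be the corresponding idempotent. For a kernel $K$ we set
\[
\Theta(K)=e_\psi\,\Hc^\bullet\big(\Fl,(\mathrm{id},F)^*K\big).
\]
This is a graded $\Lambda$-module with an action of Frobenius, and $\Theta$ sends triangles to long exact sequences. By (\ref{eq:DL}), if $\beta$ is positive then $\Theta(\Delta_\beta)$ is a direct summand of $\Hc^\bullet(\X(\beta),\Lambda)$.

\begin{prop}\label{prop:theta}
\begin{itemize}
\item[$\mathrm{(i)}$] If $K$ is of type $[a,b]$, then $\Theta(K)$ has weights in $[a,b]$.
\item[$\mathrm{(ii)}$] If $J$ is a string of $r$ simple reflections, then $\Theta(KC_JK')=0$ for all $K,K'$.
\item[$\mathrm{(iii)}$] The module $\Theta(CC)$ has weights in $[0,t]$. Its part of weight $t$ is free, non-zero and concentrated in degree $2t$.
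\end{itemize}
\end{prop}

\begin{proof}
We filter $\Fl$ by the Bruhat cells $\U v\B/\B$. The map $u\mapsto uv\B$ from $\U$ onto such a cell is a fibration in affine spaces, of dimension $d$ say. By equivariance, the pull-back of $(\mathrm{id},F)^*K$ to $\U$ is the inverse image of the complex $u\mapsto K(v\B,uv\B)$ under the Lang map $u\mapsto u^{-1}F(u)$. The contribution of the cell to $\Theta(K)$ is therefore the cohomology of
\[
\Rgc\big(\U,\ \mathcal{L}\otimes K(v\B,uv\B)\big)[2d](d),
\]
where $\mathcal{L}$ is the rank one summand of the direct image of $\Lambda$ under the Lang map given by $\psi$. This multiplicative local system restricts to a non-trivial Artin--Schreier sheaf on the simple root subgroups $\U_{i,i+1}$ with $n\nmid i$, and to the constant sheaf on the other root subgroups.

Let $M_v$ be the direct image with compact supports of $\mathcal{L}[2d](d)$ under $u\mapsto u^{-1}v\B$. It is a $(\U,\mathcal{L}^{-1})$-equivariant complex on $\Fl$ supported on the cell, and its stalk at $v\B$ is $0$ or $\Lambda$. The contribution above is the stalk at $v\B$ of the convolution $M_vK$.

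\smallskip
(i) It suffices to treat $K=\Delta_x$. Let $M$ be a $(\U,\mathcal{L}^{-1})$-equivariant complex whose stalks at the points $y\B$, $y\in W$, have weights in $[0,b]$. We claim that those of $M\Delta_s$ have weights in $[0,b+1]$; then (i) follows by induction on $l(x)$. The stalk of $M\Delta_s$ at $y\B$ is the compactly supported cohomology of $M$ on the line through $y\B$ and $ys\B$, with $y\B$ removed. For a suitable positive root $\alpha$, this set is $\U_\alpha ys\B$ if $ys>y$, and it is $\{ys\B\}\cup(\U_\alpha\smallsetminus1)y\B$ if $ys<y$. Along an orbit of $\U_\alpha$, the complex $M$ is the tensor product of a stalk with a constant or Artin--Schreier sheaf. The cohomology of such a sheaf on $\mathbb{A}^1$ or $\mathbb{G}_m$ has weights in $\{0,1\}$, which proves the claim.

\smallskip
(ii) Let $\P\supset\B$ be the parabolic subgroup of type $J$. The complex $M_vKC_J$ is the pull-back of an equivariant complex on $\G/\P$. We show that every such complex is zero. A coordinate partial flag $y\P$ is described by the function $\eta$ on $\{1,\dots,N\}$ giving the step at which each basis vector enters. It is fixed by $\U_{i,i+1}$ if and only if $\eta(i)\leq\eta(i+1)$. The stalk at $y\P$ vanishes if this happens for some $i$ with $n\nmid i$. Otherwise $\eta$ is strictly decreasing on each of $r$ intervals of length $n$, so it takes each value at most $r$ times. This is impossible, since $y\P$ has a step of dimension $r+1$.

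\smallskip
(iii) Let now $\P$ be of type $J_0$. Then $CC$ is filtered by the kernels $C\otimes\mathrm{H}^{2i}(\P/\B)[-2i]$, and
\[
\Theta(C)=e_\psi\Lambda[G/\P^F]\otimes\mathrm{H}^\bullet(\P/\B).
\]
The first factor is free and of weight $0$. It is non-zero: if $\eta$ takes the values $n,n-1,\dots,1$ on each of the $r$ intervals, then $\psi$ is trivial on the stabilizer in $\U^F$ of the corresponding point. Since $\dim\P/\B=t/2$, the result follows.
\end{proof}

\subsection{Braids acting by scalars}

We say that a braid $b$ is \emph{scalar of weight} $a$ if $\Theta(K\Delta_bC)\simeq\Theta(KC)\tw{a}$ for every kernel $K$. A product of scalar braids is scalar, and the weights add. A positive word in the generators of $J_0$ is scalar, of weight equal to its length.

For $2\leq j\leq n$, let $L_j$ be the braid of Lemma \ref{lem:wind} in which strand $(j-1)r$ winds around the $j$-th block.

\begin{lem}\label{lem:scalar}
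\begin{itemize}
\item[$\mathrm{(i)}$] If $h$ is a braid on the first $(j-1)r$ strands, then $hL_jh^{-1}$ is scalar of weight $r-1$.
\item[$\mathrm{(ii)}$] The full twist $\pi$ is scalar, of a weight between $0$ and $l(\pi)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Write $C=C_JC'$, where $J$ corresponds to the $j$-th block. Since $\Delta_h$ commutes with $C_J$, we have
\[
K\Delta_{hL_jh^{-1}}C\simeq K\Delta_h(\Delta_{L_j}C_J)\Delta_h^{-1}C'.
\]
In the filtration of $\Delta_{L_j}C_J$ given by Lemma \ref{lem:wind}, the two terms $C_{J^+}$ contribute zero by Proposition \ref{prop:theta}(ii). The remaining term gives $\Theta(KC)\tw{r-1}$.

(ii) The braid $\pi$ is the product of the elements $\bs_i\cdots\bs_{N-1}\bs_{N-1}\cdots\bs_i$ for $1\leq i<N$. Let strand $i$ lie in the block $j_0$. For $j\geq j_0$ put $h_j=\bs_i\cdots\bs_{jr-1}$, and let $h_j^*$ be the reversed word. Then
\[
h_jh_j^*=(h_{j-1}L_jh_{j-1}^{-1})\,h_{j-1}h_{j-1}^*\qquad(j>j_0),
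\]
and $h_{j_0}h_{j_0}^*$ is a positive word in the generators of $J_0$. So $h_nh_n^*$ is scalar by (i), of weight between $0$ and its length.
\end{proof}

\subsection{Reduction: from $\Theta$ to a stalk}\label{se:stalk}

We now let $B_n$ act on the first strands of the blocks. Let $\sigma$ be the positive permutation braid which carries the strands $1,2,\dots,n$ to the positions $1,r+1,\dots,(n-1)r+1$ and keeps the order of the others. For $b\in B_n\subset B_N$ put $\iota(b)=\sigma^{-1}b\sigma$. For $1\leq i<n$ we have
\begin{equation}\label{eq:band}
\iota(\bs_i)=g_i\,\bs_{ir}\,g_i^{-1},\qquad\text{where }g_i=\bs_{(i-1)r+1}\cdots\bs_{ir-1}.
\end{equation}
Indeed, both sides are the half twist along the arc that joins the first strands of the blocks $i$ and $i+1$ and passes on one side of the strands in between. We define
\[
\Psi(K)=\Theta(C\,\Delta_\sigma^{-1}K\Delta_\sigma\,C).
\]
In particular $\Psi(\delta)=\Theta(CC)$ has highest weight $t$. The other elements of $\Sym_n$ give much lower weights when $r$ is large.

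\begin{prop}\label{prop:markov}
If $x\in\Sym_n$ and $x\neq1$, then the weights of $\Psi(\Delta_x)$ are at most $t+l(x)-r$.
\end{prop}

\begin{proof}
We use induction on the least $j$ such that $x\in\Sym_j$. Write $x=usu'$ with $s=s_{j-1}$, $u,u'\in\Sym_{j-1}$ and $l(x)=l(u)+l(u')+1$. Put $a=(j-1)r$ and
\[
L'=\bs_{a+1}\cdots\bs_{a+r-1}\,\bs_{a+r-1}\cdots\bs_{a+1},
\]
so that $L_j=\bs_aL'\bs_a$. The braids $g=g_{j-1}$, $\iota(\mathbf{u})$ and $\iota(\mathbf{u}')$ involve only the first $a$ strands, so they commute with $L'$. By (\ref{eq:band}), $L'\iota(\bs)=\iota(\bs)^{-1}gL_jg^{-1}$. Hence
\[
L'\,\iota(\mathbf{x})=\iota(\mathbf{u}\bs^{-1}\mathbf{u}')\cdot hL_jh^{-1},\qquad\text{where }h=\iota(\mathbf{u}')^{-1}g.
\]
We multiply on both sides by $C$ and apply $\Theta$. On the left we use $C\Delta_{L'}\simeq C\tw{2r-2}$, and on the right Lemma \ref{lem:scalar}(i). This gives
\begin{equation}\label{eq:markov}
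\Psi(\Delta_x)\tw{r-1}\simeq\Psi(\Delta_u\Delta_s^{-1}\Delta_{u'}).
\end{equation}

The kernel on the right is filtered by $\Delta_x\tw{-1}$, $\Delta_u\Delta_{u'}\tw{-1}$ and $\Delta_u\Delta_{u'}$. In turn, $\Delta_u\Delta_{u'}$ is filtered by kernels $\Delta_y\tw{i}$ with $y\in\Sym_{j-1}$ and $i+l(y)\leq l(x)-1$. By induction and Proposition \ref{prop:theta}(iii), the weights of $\Psi(\Delta_u\Delta_{u'})$ are at most $t+l(x)-1$. If $\Psi(\Delta_x)$ is non-zero with highest weight $\tau$, then (\ref{eq:markov}) yields
\[
\tau+r-1\leq\max\big(\tau-1,\ t+l(x)-1\big),
\]
and therefore $\tau\leq t+l(x)-r$.
\end{proof}

For a kernel $K$ we denote by $K_1$ its stalk at $(\B,\B)$.

\begin{cor}\label{cor:stalk}
Let $K$ be a kernel of type $[0,r-1]$, filtered by twists of the $\Delta_x$ with $x\in\Sym_n$. Let $0\leq d<r$. Assume that $\mathrm{H}^\bullet(K_1)$ is concentrated in even degrees at most $2d$, and that $\mathrm{H}^{2i}(K_1)$ is a sum of copies of $\Lambda(-i)$. Then the weights of $\Psi(K)$ are at most $t+d$, and there is a natural isomorphism
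\[
\Psi(K)_{t+d}\simeq\mathrm{H}^{2d}(K_1)\otimes\Psi(\delta)_t,
\]
both sides being concentrated in degree $2d+2t$.
\end{cor}

\begin{proof}
Consider the triangle $K'\to K\to K''$, where $K''$ is the restriction of $K$ to the diagonal. The kernel $K'$ is filtered by kernels $\Delta_x\tw{i}$ with $1\neq x\in\Sym_n$ and $i+l(x)\leq r-1$. By Proposition \ref{prop:markov}, the weights of $\Psi(K')$ are less than $t$. Since $\B$ is connected, the cohomology sheaves of $K''$ are the kernels $\mathrm{H}^{2i}(K_1)\otimes\delta$. The one of degree $2i$ contributes weights at most $t+i$. Thus the canonical map $K\to\mathrm{H}^{2d}(K_1)\otimes\delta[-2d]$ induces an isomorphism in weight $t+d$.
\end{proof}

\section{Simplicial complexes in $\Hc^\bullet(\X)$}\label{se:main}

Throughout this section $\mathcal{G}$ is a non-empty finite simple graph without isolated vertices. We fix total orders on its vertices and on its edges.

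\subsection{A configuration of flags}

Our first aim is to produce, as the fibre of a chain of flags, a union of products of projective lines whose components are indexed by the maximal independent sets of a graph. Let $\Omega$ be the set consisting of
\begin{itemize}
\item two elements $x_{u,\varepsilon}$, $x'_{u,\varepsilon}$ for each edge $\varepsilon$ of $\mathcal{G}$ and each end $u$ of $\varepsilon$;
\item two elements $y_\varepsilon$, $y'_\varepsilon$ for each edge $\varepsilon$;
\item one element $z_{u,\varepsilon}$ for each vertex $u$ and each edge $\varepsilon$ at $u$ other than the last one.
\end{itemize}
We put $n=|\Omega|$, which is at most $8$ times the number of edges.

We partition $\Omega$ into ordered \emph{columns}, and also into ordered \emph{rows}. A vertex $u$ with edges $\varepsilon_1<\dots<\varepsilon_d$ gives the column
\[
(x_{u,\varepsilon_1},\,x'_{u,\varepsilon_1},\,z_{u,\varepsilon_1},\,x_{u,\varepsilon_2},\,x'_{u,\varepsilon_2},\,z_{u,\varepsilon_2},\,\dots,\,x_{u,\varepsilon_d},\,x'_{u,\varepsilon_d}),
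\]
and each $y_\varepsilon$ and each $y'_\varepsilon$ forms a column by itself. An edge $\varepsilon$ with ends $u<u'$ gives the row
\[
(x_{u,\varepsilon},\,x'_{u,\varepsilon},\,y_\varepsilon,\,y'_\varepsilon,\,x_{u',\varepsilon},\,x'_{u',\varepsilon}),
\]
and each $z_{u,\varepsilon}$ forms a row by itself.

We list the columns of the vertices in order, inserting $y_\varepsilon$ and then $y'_\varepsilon$ between the column of the smaller end of $\varepsilon$ and that of the next vertex. This defines a total order $<_1$ on $\Omega$. Similarly, we list the rows of the edges in order, inserting $z_{u,\varepsilon}$ between the row of $\varepsilon$ and that of the next edge. This defines a total order $<_2$. By construction:
\begin{equation}\label{eq:agree}
\text{the orders $<_1$ and $<_2$ agree on each column and on each row.}
\end{equation}
A column and a row have at most one common element, unless they meet in a pair $\{x_{u,\varepsilon},x'_{u,\varepsilon}\}$. Such a pair is called a \emph{junction}.

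A \emph{gap} is a pair of elements that are consecutive in a column or in a row. The junctions are exactly the gaps that belong both to a column and to a row. Let $V$ be the set of gaps, and let $\Gamma$ be the graph on $V$ in which two gaps are adjacent when they are consecutive in a column or in a row. We have $|V|\leq2n$.

\begin{lem}\label{lem:Gamma}
The complex $\Ind(\Gamma)$ is homotopy equivalent to an iterated suspension of $\Ind(\mathcal{G})$.
\end{lem}

\begin{proof}
Two successive junctions of a column are joined by a path with two inner vertices, both of degree $2$. By Lemma \ref{lem:contract} we may contract each column of a vertex to a point. What remains is $\mathcal{G}$, with each edge subdivided by three vertices. One more application of the lemma for each edge gives $\mathcal{G}$.
\end{proof}

A gap in a column consists of the $i$-th and $(i+1)$-th elements of $\Omega$ for $<_1$, for some $i$, and we attach to it the letter $s_i$. Let $t_1$ be the word formed by the letters of the junctions. Let $c_1$ be the word formed by the letters of the other column gaps, in increasing order. Define $t_2$ and $c_2$ in the same way, using the rows and $<_2$. On the vector space with basis $\Omega$ the two orders define flags $E_\bullet$ and $E'_\bullet$. Let $\omega\in\Sym_n$ be their relative position. We consider the word
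\begin{equation}\label{eq:word}
c_1\ t_1\ \underline{c_1}\ \ \omega\ \ c_2\ \underline{t_2}\ \underline{c_2}\ \ \omega^{-1}.
\end{equation}
The underlined letters are called \emph{optional}, and the other letters of $c_1$, $t_1$, $c_2$ are called \emph{fixed}. Each $v\in V$ gives one fixed letter and one optional letter.

For $I\subset V$, let $A_I$ be the convolution product obtained from (\ref{eq:word}) as follows. We replace $\omega^{\pm1}$ by $\Delta_{\omega^{\pm1}}$ and each fixed letter $s$ by $C_s$. We replace the optional letter $s$ of $v$ by $C_s$ if $v\in I$, and by $\delta$ otherwise. Then $A_I=f_!\Lambda$, where $f:Z_I\to\Fl\times\Fl$ sends a chain of flags to its two ends. Here $Z_I$ is the smooth variety of chains in which each step lies in the support of the corresponding factor. Fix a point $0\in\mathbb{P}^1$.

\begin{prop}\label{prop:fibre}
The fibre of $f:Z_I\to\Fl\times\Fl$ over $(\B,\B)$, with its reduced structure, is isomorphic to $\mathbb{A}^{l(\omega)}\times F_I$, where
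\[
F_I=\big\{\xi\in(\mathbb{P}^1)^V\ \big|\ \{v\mid\xi_v\neq0\}\text{ is an independent subset of }I\big\}.
\]
For $v\in I$, the divisor $Z_{I\smallsetminus v}$ of $Z_I$ is cut out on this fibre by the equation $\xi_v=0$.
\end{prop}

\begin{proof}
Only the first $n$ steps of the flags move, so we may work in $\GL(\Omega)$ and take $E_\bullet$ as the first and last flag. The last flag but one runs over a Bruhat cell of dimension $l(\omega)$, on which a unipotent group fixing $E_\bullet$ acts simply transitively. This splits off the factor $\mathbb{A}^{l(\omega)}$, and we may assume that the last flag but one is $E'_\bullet$.

Let $\P$ and $\P'$ be the stabilizers of the partial flags defined by the columns and by the rows. The two flags on either side of the step $\omega$ are $gE_\bullet$ and $gE'_\bullet$ for some $g$. They refine these partial flags, so $g\in\P\cap\P'$. The group $\P\cap\P'$ consists of the invertible matrices whose entry $(i,j)$ vanishes unless the column and the row of $i$ are both weakly before those of $j$. By (\ref{eq:agree}) such an entry is on or above the diagonal for both orders, except when $(i,j)=(x'_{u,\varepsilon},x_{u,\varepsilon})$. So we may take $g$ in the product of the groups $\GL_2$ of the junctions. The pair $(gE_\bullet,gE'_\bullet)$ is thus given by one point $\xi_v\in\mathbb{P}^1$ for each junction $v$, where $0$ corresponds to $g=1$. It differs from $(E_\bullet,E'_\bullet)$ only at the junctions.

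Consider the part $c_1t_1\underline{c_1}$ of the chain, and a column gap $v$ with letter $s_i$. If $v$ is not a junction, the $i$-dimensional subspace of the flag changes from $E_i$ to some subspace $D_i$ at the fixed letter, and back to $E_i$ at the optional letter. In particular $D_i=E_i$ if $v\notin I$. If $v$ is a junction, it changes once, from $E_i$ to the subspace $D_i$ given by $\xi_v$.

Junctions are never consecutive. For two consecutive gaps of a column, the order of the letters therefore shows that the pair of subspaces of dimensions $i$ and $i+1$ takes each of the values
\[
(E_i,E_{i+1}),\qquad(D_i,E_{i+1}),\qquad(D_i,D_{i+1}),\qquad(E_i,D_{i+1}).
\]
The subspaces that belong to no gap are constant. So the conditions for a chain of flags are $E_{i-1}\subset D_i\subset E_{i+1}$ for each gap, and $D_i\subset D_{i+1}$ for consecutive gaps. The first says that $D_i$ is a point $\xi_v$ of a projective line, with origin $E_i$. Given the first, the second says that $D_i=E_i$ or $D_{i+1}=E_{i+1}$.

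The part $c_2\underline{t_2}\,\underline{c_2}$ is treated in the same way, with $E'_\bullet$ and the rows. There the subspace of a junction $v$ starts at the value given by $\xi_v$ and returns to $0$ at the optional letter, so that $\xi_v=0$ if $v\notin I$. In all cases the optional step of $v$ goes from $\xi_v$ to $0$, which gives the last assertion.
\end{proof}

\subsection{The top weight}

We apply Section \ref{se:whit} with $n=|\Omega|$ and $r=2|V|+n^2$. Each $A_I$ is then of type $[0,r-1]$. Let $A$ be the kernel obtained from (\ref{eq:word}) in the same way as $A_V$, except that every optional letter $s$ is replaced by $\Delta_s^{-1}$.

\begin{prop}\label{prop:top}
Assume that $e>4N^2$. The weights of $\Psi(A)$ are at most $t+l(\omega)$. Up to a shift of degrees, $\Psi(A)_{t+l(\omega)}$ is a direct sum of one or more copies of $\widetilde{\mathrm{H}}^\bullet(\Ind(\Gamma),\Lambda)$.
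\end{prop}

\begin{proof}
The variety $F_I$ is the union of the $(\mathbb{P}^1)^{I'}$ over the independent subsets $I'$ of $I$, and it is paved by affine spaces. It equals $(\mathbb{P}^1)^I$ if $I$ is independent, and it has dimension less than $|I|$ otherwise. By Proposition \ref{prop:fibre}, we may apply Corollary \ref{cor:stalk} to $A_I$ with $d=l(\omega)+|I|$. Thus the weights of $\Psi(A_I)$ are at most $t+d$, and
\begin{equation}\label{eq:vertex}
\Psi(A_I)_{t+d}\simeq
\begin{cases}
\Psi(\delta)_t(-d)[-2d]&\text{if $I$ is independent,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}

Let $v\notin I$. The divisor $Z_I$ of $Z_{I\cup v}$ defines a Gysin morphism $A_I\to A_{I\cup v}[2](1)$. Assume that $I\cup v$ is independent. The class of a Cartier divisor is compatible with pull-back. So on the stalks at $(\B,\B)$ this morphism induces the Gysin map of the reduced divisor $\xi_v=0$ in $\mathbb{A}^{l(\omega)}\times(\mathbb{P}^1)^{I\cup v}$. That map preserves the canonical generators of the top cohomology groups. By the naturality in Corollary \ref{cor:stalk}, the induced map on the modules (\ref{eq:vertex}) is the identity.

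Now let $j$ be the inclusion in $Z_V$ of the complement of the divisors $Z_{V\smallsetminus v}$, which have normal crossings. Since $\Delta_s^{-1}=\nabla_s[2](1)$, we have $A=f_!j_*\Lambda[2|V|](|V|)$. By purity,
\[
\mathrm{R}^aj_*\Lambda=\bigoplus_{|V\smallsetminus I|=a}\Lambda_{Z_I}(-a).
\]
The canonical filtration of $j_*\Lambda$ therefore gives a spectral sequence converging to $\Psi(A)$. Its first page is the sum of the modules $\Psi(A_I)(|I|)[\,|V|+|I|\,]$, and its first differential is the alternating sum of the Gysin maps.

All weights on the first page are at most $t+l(\omega)$. In that weight, by (\ref{eq:vertex}), there is one copy of $\Psi(\delta)_t$ for each independent set $I$, including the empty one, in total degree $|I|$ plus a constant. These terms lie on a single row, which is the augmented cochain complex of $\Ind(\Gamma)$ tensored with $\Psi(\delta)_t$. The spectral sequence degenerates on the second page, and we conclude by Proposition \ref{prop:theta}(iii).
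\end{proof}

It remains to replace the kernels $C_J$ by full twists, and to remove the negative crossings.

\begin{thm}\label{thm:braid}
There are a positive braid $\beta\in B_N$ and an integer $R$, depending only on $\mathcal{G}$, such that $\widetilde{\mathrm{H}}^\bullet(\Ind(\mathcal{G}),\Zl)$ is, up to a shift, a direct summand of $\Hc^\bullet(\X(\beta),\Zl)$ whenever $e>R$. The integers $N$, $R$ and $l(\beta)$ are bounded by a polynomial in $n$.
\end{thm}

\begin{proof}
Let $\alpha_m\in B_n$ be obtained from (\ref{eq:word}) by replacing each fixed letter $s$ by $\bs^{2m}$, each optional letter by $\bs^{-1}$, and each of $\omega$ and $\omega^{-1}$ by its positive lift. Put $k=|V|+1$ and
\[
\beta=\pi_{J_0}^m\ \sigma^{-1}\alpha_m\sigma\ \pi^k\ \pi_{J_0}^m .
\]
This braid is positive, because $\pi$ is central and each of the $k$ negative factors $\sigma^{-1}$, $\bs^{-1}$ can be absorbed by one copy of $\pi$.

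The word for $\beta$ contains factors $\pi_J^m$, with $J$ a string: one for each fixed letter and two for each block. Let $t_0$ be the sum of $l(w_J)$ over these factors, and let $b_0$ be the number of letters $\bs_i^{\pm1}$ in the rest of the word. Neither depends on $m$. We choose
\[
m=t_0+b_0+1,\qquad R=2mt_0+2b_0,\qquad a_0=(2m-1)t_0 .
\]
The polynomial bounds are clear. Also $R\geq4N^2$, because $b_0\geq l(\pi^k)\geq N^2$. All the weights below lie in $[-b_0,2mt_0+b_0]$, so they can be compared when $e>R$.

Replacing each factor $\pi_J^m$ by $C_J$ turns $\Delta_\beta$ into
\[
K=C\,\Delta_\sigma^{-1}A\,\Delta_\sigma\,\Delta_\pi^k\,C .
\]
By Lemma \ref{lem:scalar}, $\Theta(K)\simeq\Psi(A)\tw{\kappa}$ with $0\leq\kappa\leq l(\pi^k)$. So the weights of $\Theta(K)$ are at most $\tau=t+l(\omega)+\kappa$, and $\tau\geq0$.

We apply Lemma \ref{lem:twist} to each factor $\pi_J^m$. This shows that $\Delta_\beta$ is filtered by
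\begin{itemize}
\item exactly one copy of $K\tw{a_0}$;
\item kernels $K\tw{a}$ with $0\leq a<a_0$;
\item products involving at least one term of Lemma \ref{lem:twist}(iii).
\end{itemize}
The products of the third kind are of type $[-b_0,\,2mt_0-m+b_0]=[-b_0,\,a_0-1]$. By Proposition \ref{prop:theta}(i), only the first kernel contributes to the weight $\tau+a_0$. Hence, up to shift and twist,
\[
\Theta(\Delta_\beta)_{\tau+a_0}\simeq\Theta(K)_\tau\simeq\Psi(A)_{t+l(\omega)} .
\]
The left-hand side is a direct summand of $\Hc^\bullet(\X(\beta),\Lambda)$. The theorem follows from Proposition \ref{prop:top} and Lemma \ref{lem:Gamma}.
\end{proof}

\subsection{Reduction: from braids to permutations}

In the next statement we indicate the size of the base field by a subscript.

\begin{prop}\label{prop:perm}
Let $\beta\in B_N$ be a positive braid of length $k\geq1$. There is $w\in\Sym_{Nk}$, depending only on $\beta$, such that $\bigoplus_i\Hc^i(\X_{q^k}(\beta),\Zl)$ is isomorphic to a direct summand of $\bigoplus_i\Hc^i(\X_q(w),\Zl)$ whenever $\ell$ does not divide $|\GL_{Nk}(q)|$.
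\end{prop}

\begin{proof}
Write $\beta=\bs_{i_1}\cdots\bs_{i_k}$. Let $\L=(\GL_N)^k$ be the block diagonal Levi subgroup of $\G=\GL_{Nk}$, and let $\V$ be the unipotent radical of the corresponding standard parabolic subgroup. Let $c$ be the block permutation matrix such that $F'=\mathrm{ad}(c)\circ F$ acts on $\L$ by
\[
(g_1,\dots,g_k)\mapsto(F(g_2),\dots,F(g_k),F(g_1)).
\]
Then $L=\L^{F'}\simeq\GL_N(q^k)$. We put $y=(s_{i_1},\dots,s_{i_k})$ and $w=yc$.

Let $\X_\L(y)$ be the Deligne--Lusztig variety of $(\L,F')$ attached to $y$. The map
\[
(\B_1,\dots,\B_k)\mapsto(\B_1,F(\B_2),\dots,F^{k-1}(\B_k),F^k(\B_1))
\]
is a universal homeomorphism from $\X_\L(y)$ onto $\X_{q^k}(\beta)$. The element $c$ normalizes $\L$ and its standard Borel subgroup. By the transitivity of Deligne--Lusztig varieties (\cite[Lemma 3]{Lu2}, see also \cite[\S7]{DM2}) we have
\[
\X_q(w)\simeq\Y\times_L\X_\L(y),\qquad\text{where }\Y=\{g\V\mid g^{-1}F(g)\in\V c\V\},
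\]
and $L$ acts freely on $\Y$. The K\"unneth formula for amalgamated products \cite[\S3]{BR1} gives
\[
\Rgc(\X_q(w),\Lambda)\simeq\Rgc(\Y,\Lambda)\otimes^{\mathrm{L}}_{\Lambda L}\Rgc(\X_\L(y),\Lambda).
\]

Since $\ell\nmid|L|$, we may enlarge $\Lambda$, keeping it unramified, so that $\Lambda L$ is a product of matrix algebras over $\Lambda$. These are indexed by the irreducible characters $\rho$ of $L$. Under the resulting Morita equivalences, the two complexes on the right become families of perfect complexes of $\Lambda$-modules $P_\rho$ and $Q_\rho$. We obtain
\[
\Rgc(\X_q(w),\Lambda)\simeq\bigoplus_\rho P_\rho\otimes^{\mathrm{L}}_\Lambda Q_\rho,\qquad
\Rgc(\X_\L(y),\Lambda)\simeq\bigoplus_\rho Q_\rho^{\oplus\rho(1)}.
\]
The Euler characteristic of $P_\rho$ is the degree of the Lusztig induction of $\rho$, which is $\pm|G|_{p'}|L|_{p'}^{-1}\rho(1)$ by \cite[Proposition 12.17]{DM1}. So the total cohomology of $P_\rho$ has rank at least $\rho(1)$. As $\Lambda$ is a discrete valuation ring, $P_\rho$ has a direct summand which is a sum of $\rho(1)$ shifted copies of $\Lambda$. This proves the proposition.
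\end{proof}

\subsection{Main results}

We can now prove the theorem of the introduction.

\begin{thm}\label{thm:main}
There is a constant $\gamma$ with the following property. For every simplicial complex $\mathsf{S}$ with at most $a$ simplices, $a\geq2$, there are $N\leq a^\gamma$ and $w\in\Sym_N$ such that $\bigoplus_i\widetilde{\mathrm{H}}^i(\mathsf{S},\Zl)$ is isomorphic to a direct summand of $\bigoplus_i\Hc^i(\X(w),\Zl)$, for all $q$ and all $\ell\nmid|\GL_N(q)|$.
\end{thm}

\begin{proof}
We may assume that $\mathsf{S}$ is non-empty. Its barycentric subdivision is $\Ind(\mathcal{G})$ for a graph $\mathcal{G}$ with at most $a$ vertices. If $\mathcal{G}$ has an isolated vertex, then $\mathsf{S}$ is contractible and there is nothing to prove. Otherwise $n\leq4a^2$. Let $\beta$ and $R$ be given by Theorem \ref{thm:braid}. By adding strands we view $\beta$ in $B_{N'}$, where $N'\geq R$ is still bounded by a polynomial in $a$. Put $k=l(\beta)$ and $N=N'k$, and let $w\in\Sym_N$ be given by Proposition \ref{prop:perm}.

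If $\ell\nmid|\GL_N(q)|$, then $\ell\neq p$ and $\ell\nmid q^{kj}-1$ for $1\leq j\leq N'$. So the order of $q^k$ modulo $\ell$ exceeds $R$, and Theorem \ref{thm:braid} applies to $\X_{q^k}(\beta)$. We conclude by Proposition \ref{prop:perm}.
\end{proof}

Combined with Lemma \ref{lem:small}, this gives the corollary of the introduction, in a slightly stronger form.

\begin{cor}\label{cor:primes}
There are constants $c>0$ and $N_0$ such that, if $N\geq N_0$ and $2\leq m\leq\exp(N^c)$, there is $w\in\Sym_N$ for which some $\Hc^i(\X(w),\Zl)$ has a direct summand $\Zl/m$, for all $q$ and all $\ell\nmid|\GL_N(q)|$. In particular, Conjecture $\mathrm{T}$ fails for $\GL_N(q)$ for every $q$ and all $N$ large enough in terms of $q$.
\end{cor}

\begin{proof}
Take $c<1/\gamma$. For $N$ large, Theorem \ref{thm:main} applied to the complex of Lemma \ref{lem:small} gives an element $w$ of $\Sym_{N_1}$ with $N_1\leq N$. Viewing $w$ in $\Sym_N$ replaces $\X(w)$ by a disjoint union of copies of itself. The module $\Zl/m$ is zero or indecomposable, so it is a summand of a single cohomology group.

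The integer $|\GL_N(q)|$ has at most $N^2\log_2q$ prime divisors. For $N$ large there is therefore a prime $\ell\leq\exp(N^c)$ which does not divide it, and we take $m=\ell$.
\end{proof}

\begin{cor}\label{cor:classical}
For every $q$, Conjecture $\mathrm{T}$ fails for all special linear, unitary, symplectic and special orthogonal groups over $\mathbb{F}_q$ of sufficiently large rank.
\end{cor}

\begin{proof}
The varieties $\X(w)$ depend only on the adjoint group. Each of these groups has an $F$-stable standard Levi subgroup of the same adjoint type as $\GL_N(q)$, or as $\GL_N(q^2)$ in the unitary case, where $N$ is at least half the rank. For $w$ in its Weyl group, $\X(w)$ is a disjoint union of copies of the corresponding variety of the Levi subgroup. In the unitary case we take $w$ trivial in one of the two factors exchanged by $F$; the variety is then universally homeomorphic to one of $\GL_N(q^2)$, as in the proof of Proposition \ref{prop:perm}. Since $|G|$ has $O(N^2\log q)$ prime divisors, we conclude as in Corollary \ref{cor:primes}.
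\end{proof}

\begin{rmk}
Let $\Y(\dot w)\to\X(w)$ be the usual covering, whose Galois group is a finite torus of $G$. For $\ell\nmid|G|$ the cohomology of $\X(w)$ is a direct summand of that of $\Y(\dot w)$, so the same statements hold for $\Y(\dot w)$.

We have made no attempt to optimize $\gamma$. The ranks produced by the proof are very large, and we do not know the smallest group for which Conjecture T fails. The construction also says nothing about the particular varieties that occur in Brou\'e's conjecture. It does show that a torsion-freeness theorem for those varieties must use their special properties, or else impose on $\ell$ a lower bound that grows faster than any polynomial in the rank.
\end{rmk}

\end{document}
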